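\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=2.5cm,bottom=2.5cm,left=2cm,right=2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\len}{\mathcal L}
\newcommand{\tg}{{\bf t}}
\newcommand{\nr}{{\bf n}}
\newcommand{\one}{{\bf 1}}
\renewcommand{\epsilon}{\varepsilon}

\title{Gaussian fluctuations around motion by curvature\\
for the zero temperature Ising model on $\Z^2$}
\author{Claude}
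\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract:}
Under the zero temperature Glauber dynamics of the Ising model on $\Z^2$, a droplet of size $N$ is known to shrink by anisotropic motion by curvature. We determine the fluctuations around this limit, answering a question of Lacoin, Simenhaus and Toninelli. For smooth droplets, convex or not, the displacement of the interface is of order $\sqrt N$. Once rescaled, it converges in law, uniformly in space and time, to the solution of the linearised curvature flow driven by a white noise whose intensity is the mobility. For every convex droplet, we also prove that the extinction time has Gaussian fluctuations of order $N^{3/2}$. This gives the cutoff window and profile of the dynamics in a square with plus boundary condition.

\section{Introduction}

A droplet of one stable phase surrounded by the other is expected to shrink at a speed proportional to the curvature of its boundary~\cite{Lif}. This deterministic law is the first term of a finer prediction. For a planar droplet of size $N$ observed on the time scale $N^2$, the phenomenological theory (see Spohn~\cite{Spohn}) gives the outward normal speed as:
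\begin{equation}\label{eq_phenom}
V=-a(\theta)\kappa+\sqrt{\frac{\mu(\theta)}{N}}\,\dot W .
\end{equation}
Here $\kappa$ is the curvature, $\theta$ the tangent angle, $a$ the anisotropy, $\mu$ the mobility and $\dot W$ a space-time white noise along the curve. Equation~\eqref{eq_phenom} is formal, but it has two precise consequences. The probability of following an atypical trajectory should decay like $\exp\big[-N\iint (V+a\kappa)^2/(2\mu)\big]$. Typical deviations should be of order $N^{-1/2}$ and solve the linearisation of~\eqref{eq_phenom}.

The basic model with local interactions in which these predictions can be tested is the zero temperature Glauber dynamics of the Ising model on $\Z^2$. Following~\cite{Spohn,CSS,CL,CMST}, Lacoin, Simenhaus and Toninelli proved convergence to motion by curvature, first for convex droplets~\cite{LST1} and then for smooth Jordan domains~\cite{LST2}. Their theorems give no rate, and the first open problem stated in~\cite{LST2} is to find the fluctuations of the boundary around its limit. Dagallier~\cite{Dag} obtained large deviation bounds of the predicted form for a reversible modification of the dynamics, in which the droplet may grow at its extremal points. His work, which takes the Gaussian picture~\eqref{eq_phenom} as a guide, is the starting point of this article. For mean field models, the large deviation cost is discussed in~\cite{BBP}.

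Fluctuations are understood for interfaces with a simpler geometry. A monotone Ising interface is the height function of the symmetric simple exclusion process (SSEP), whose fluctuations out of equilibrium are classical~\cite{Rav}; see~\cite{FSSX,KMS} for Young diagrams and the Ising quadrant. Equilibrium fluctuations of $\nabla\phi$ interfaces were obtained in~\cite{GOS}, and interface fluctuations for the Glauber+Kawasaki process are studied in~\cite{FLS}. A closed Ising contour, however, has \emph{poles}, where one of its coordinates has a local extremum. There the length decreases irreversibly and the mapping to the SSEP fails. The droplet thus consists of several exclusion processes coupled through free boundaries, whose number may change in time. Entropy methods do not apply directly either, since the dynamics is absorbed at the empty droplet.\\

In this work, we prove the prediction on typical fluctuations for the unmodified zero temperature dynamics. We obtain the optimal rate $N^{-1/2}$ in the hydrodynamic limit, and a central limit theorem for the whole interface in the uniform topology, poles included. For convex droplets we follow the evolution to its end and prove a central limit theorem for the extinction time. To our knowledge, these are the first results on fluctuations of a closed interface around motion by curvature for a lattice model with local interactions. We do not address positive temperatures or large deviations.

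The main idea is to smooth the contour \emph{along its own length}, rather than in space. The smoothed contour satisfies a version of~\eqref{eq_phenom} directly, so that no replacement lemma is needed for the drift. The poles only produce error terms, which turn out to be much smaller than $N^{-1/2}$.\\

Section~\ref{sec_results} contains the model, the results and a sketch of the argument. Section~\ref{sec_words} reduces the spin dynamics to a dynamics on words, and Section~\ref{sec_poles} controls the poles. The evolution is linearised in Section~\ref{sec_generator} and the noise is identified in Section~\ref{sec_clt}. Section~\ref{sec_extinction} deals with the extinction time. Deterministic estimates are gathered in two appendices.

\section{Model and results}\label{sec_results}

\subsection{Zero temperature Glauber dynamics}

A spin $\pm1$ is attached to each unit square, or \emph{block}, of $\Z^2$. Each block has a Poisson clock of rate $1$. When it rings, the spin takes the sign of the majority of its four neighbours, ties being broken by a fair coin. A spin with at least three neighbours of the opposite sign is called \emph{unstable}.

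The droplet $\D^N_t\subset\R^2$ is the union of the blocks carrying a $-$ spin at time $N^2t$, rescaled by $1/N$. The parameter $N$ need not be an integer, and all our statements are uniform over translations of the lattice. We say that a set $\D$ is \emph{$\delta$-close} to $D$ if:
\begin{equation}
\{x:\mathrm{dist}(x,D^c)>\delta\}\subset \D\subset\{x:\mathrm{dist}(x,D)\le\delta\}.
\end{equation}

\subsection{Motion by curvature}

Curves are oriented counterclockwise. We write $s$ for arclength, $\tg=(\cos\theta,\sin\theta)$ for the tangent, $\nr$ for the outward normal and $\kappa=\partial_s\theta$. The anisotropy and mobility are:
\begin{equation}
a(\theta)=\frac1{2(|\cos\theta|+|\sin\theta|)^2},\qquad
\mu(\theta)=\frac{|\cos\theta\sin\theta|}{|\cos\theta|+|\sin\theta|}.
\end{equation}
The function $a$ is Lipschitz but not $C^1$, and $\int_0^{2\pi}a=2$.

\begin{defi}\label{def_regular}
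A family $(D_t)_{t\le T}$ of Jordan domains with boundaries $\gamma_t$ is a regular solution with parameters $(\rho,k)$ if:
\begin{itemize}
\item each point of $\gamma_t$ is touched by a disk of radius $\rho$ from inside and from outside $D_t$, and $t\mapsto\gamma_t$ is $\rho^{-1}$-Lipschitz in Hausdorff distance;
\item each of the two components of the tangent to $\gamma_0$ changes sign at most $k$ times;
\item for each smooth $G:[0,T]\times\R^2\to\R$ and almost every $t$,
\begin{equation}\label{eq_weak}
\frac{d}{dt}\int_{D_t}G=\mathcal F_{t,G}(D_t),\qquad
\mathcal F_{t,G}(D):=\int_D\partial_tG-\int_{\partial D}G\,a(\theta)\kappa\,ds .
\end{equation}
\end{itemize}
\end{defi}

We use the following result of~\cite[Theorems 2.1 and 2.2]{LST2}. Let $D$ be bounded by a $C^\infty$ Jordan curve with finitely many inflection points, and set $T_*=|D|/2$. Then the equation $V=-a\kappa$ has a unique solution starting from $D$, which consists of Jordan curves with continuous curvature for $t<T_*$ and shrinks to a point at $T_*$. It is thus a regular solution on $[0,T]$ for each $T<T_*$. Moreover, the extinction time
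\[
\mathcal T_N:=\inf\{t:\D^N_t=\emptyset\}
\]
of the discretisation of $D$ converges to $T_*$ in probability.

For convex bodies (compact convex sets with non-empty interior) no smoothness is needed. The next statement is proven in Appendix~\ref{app_convex} by classical arguments.

\begin{prop}\label{prop_convex}
Let $D$ be a convex body, $T_*=|D|/2$ and $\varrho(t)=\min\{t,T_*-t\}^{1/2}$. There is a continuous decreasing family $(D_t)_{t<T_*}$ of convex bodies with $D_0=D$ and $|D_t|=2(T_*-t)$, which is a regular solution on each compact subinterval of $(0,T_*)$. With constants depending on $D$, the curvature of $\gamma_t$ is at most $C/\varrho(t)$, and the inradius and diameter of $D_t$ lie between $c\sqrt{T_*-t}$ and $C\sqrt{T_*-t}$.
\end{prop}

This family is unique, since by Lemma~\ref{lemm_chain} it is the scaling limit of the droplet.

\subsection{Results}

Our first result is the optimal rate in the hydrodynamic limit.

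\begin{theo}\label{theo_rate}
Let $(D_t)_{t\le T}$ be a regular solution, and assume that $\gamma_0$ has length $\len\le N^3$. Let $\D^N_0$ be $N^{-1/2}$-close to $D_0$. For each $p\ge1$ there is $C=C(\rho,k,T,p)$ such that, for all $\lambda\ge1$:
\begin{equation}
\Prob\Big(\D^N_t\text{ is }\lambda N^{-1/2}\text{-close to }D_t\text{ for all }t\le T\Big)\ge1-C\len\lambda^{-p}-CN^{-p}.
\end{equation}
\end{theo}

\noindent\textbf{Fluctuations of the interface}\\
Fix a regular solution and let $\Sigma=\{(t,x):t\le T,\ x\in\gamma_t\}$. Let $W$ be a white noise on $\Sigma$ for the measure $ds\,dt$, and let $\partial_t^\perp=\partial_t-a\kappa\,\nr\cdot\nabla$ be the time derivative along the normal motion. The linearisation of~\eqref{eq_phenom} reads:
\begin{equation}\label{eq_spde}
\partial_t^\perp h=\partial_s\big(a(\theta)\partial_sh\big)+a(\theta)\kappa^2h+\sqrt{\mu(\theta)}\,\dot W,\qquad h(0,\cdot)=0 .
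\end{equation}
A solution is a random element $h$ of $C(\Sigma)$ such that, for all smooth $G$ and $t\le T$:
\begin{equation}\label{eq_spde_weak}
\int_{\gamma_t}hG\,ds=\int_0^t\!\!\int_{\gamma_{t'}}h\,\big[\partial_t^\perp G+\partial_s(a\partial_sG)\big]\,ds\,dt'+\int_0^t\!\!\int_{\gamma_{t'}}G\sqrt{\mu}\,dW .
\end{equation}
There is a unique solution, and it is a centred Gaussian field (see Appendix~\ref{app_linear}). For $f\in C(\gamma_t)$ with $|f|<\rho$, let $D_t[f]$ be the domain bounded by $\{x+f(x)\nr(x):x\in\gamma_t\}$.

\begin{theo}\label{theo_clt}
Let $(D_t)_{t\le T}$ be a regular solution and let $\D_0^N$ be $o(N^{-1/2})$-close to $D_0$. There are random functions $h^N\in C(\Sigma)$, converging in law for the uniform norm to the solution $h$ of~\eqref{eq_spde}, such that for each $\epsilon>0$:
\begin{equation}
\lim_{N\to\infty}\Prob\bigg(\forall t\le T,\quad D_t\Big[\frac{h^N_t-\epsilon}{\sqrt N}\Big]\subset\D^N_t\subset D_t\Big[\frac{h^N_t+\epsilon}{\sqrt N}\Big]\bigg)=1 .
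\end{equation}
\end{theo}

The theorem covers all the initial domains of~\cite{LST2}, up to any time before extinction. In particular, poles may merge and disappear during the evolution. They leave no trace in~\eqref{eq_spde} other than the vanishing of $\mu$: there is no boundary condition, drift or extra noise at the poles.\\

\noindent\textbf{Extinction time}

\begin{theo}\label{theo_ext}
Let $D$ be any convex body, $(D_t)$ the flow of Proposition~\ref{prop_convex}, and let $\D_0^N$ be $o(N^{-1/2})$-close to $D$. Then $\sqrt N(\mathcal T_N-|D|/2)$ converges in law to a centred Gaussian variable of variance:
\begin{equation}
\sigma_D^2=\frac14\int_0^{T_*}\!\!\int_{\gamma_t}\mu(\theta)\,ds\,dt\in(0,\infty).
\end{equation}
\end{theo}

Consider the dynamics in an $N\times N$ square with $+$ boundary condition. Let $d_N(t)$ be its total variation distance to equilibrium at (unscaled) time $t$, from the worst initial condition. The equilibrium is the $+$ configuration, and a droplet never leaves a square containing it. By monotonicity, $d_N(t)$ is therefore the probability that a square droplet survives until time $t$.

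\begin{coro}[Cutoff profile]
With $\Phi$ the standard Gaussian distribution function,
\begin{equation}
\forall x\in\R,\qquad\lim_{N\to\infty}d_N\Big(\frac{N^2}2+xN^{3/2}\Big)=1-\Phi\big(x/\sigma_{[0,1]^2}\big).
\end{equation}
\end{coro}

\subsection{Heuristics: stirring the edges of the contour}\label{sec_heur}

Read the contour as a cyclic word, whose letters are the four unit vectors. Flipping a corner exchanges two consecutive letters. As each exchange has rate $1/2$, the position $x(j)$ of the $j$-th vertex has drift $\frac12[x(j+1)+x(j-1)-2x(j)]$. This is linear, so an average $X$ of $x$ over $n\gg1$ consecutive indices has drift close to $\frac12X''$. The normal component of this drift is:
\begin{equation}\label{eq_key}
-\tfrac12|X'|^2\kappa=-\|X'\|_1^2\,a(\theta)\kappa,
\end{equation}
where $\theta,\kappa$ refer to the curve $X$. Now $X'$ is an average of letters, so $\|X'\|_1=1$ unless two opposite letters occur in the averaging window. Away from the poles, $X$ thus moves by curvature up to a martingale.

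At a pole, opposite letters cancel. A pole of curvature $1/N$ should have about $n^2/N$ transverse letters in a window of $n$ edges, and it then perturbs the rescaled curve by about $(n/N)^2$. On the other hand, the slope of $X$ fluctuates by $n^{-1/2}$, which causes nonlinear errors of order $1/n$. For $n=N^{2/3}$, both errors are $N^{-2/3}\ll N^{-1/2}$.

\subsection{Outline of the proof and notations}

The proof is a continuity argument. We call a contour good if it is locally almost straight, has no fold, and if its smoothed version is $C^1$-close to $\gamma_t$. We show that, as long as the contour is good, it satisfies these properties with better constants. Section~\ref{sec_poles} does this for the first two properties, and Section~\ref{sec_generator} for the third. The contour therefore remains good, and along the way we identify its displacement with a linear functional of the noise.

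Until Section~\ref{sec_extinction}, a regular solution with $\len\le N^3$ is fixed and $N$ is large. Constants, including those in $\lesssim$ and $O(\cdot)$, depend only on $\rho,k,T$. We ignore integer parts and use the scales:
\begin{equation}
\begin{gathered}
K=N^{1/300},\qquad n=N^{2/3},\qquad m=Kn,\qquad M=K^2n,\\
\ell=n/N,\qquad\omega=K^4\ell,\qquad\Theta=K^7\ell,\qquad H=n\Theta=K^7N^{1/3}.
\end{gathered}
\end{equation}
Note that $M\omega=H/K$ and $N^{3/5}=nK^{-20}$.

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability at most $Ce^{-N^c}$. Polynomially many such events hold simultaneously w.o.p. We repeatedly use Bernstein's inequality for martingales~\cite{DvZ} in the following form. If a martingale starts at $0$, has jumps at most $b$ and predictable bracket at most $v$, then:
\begin{equation}\label{eq_bernstein}
\text{w.o.p., its absolute value stays below }K(\sqrt v+b).
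\end{equation}

\section{From spins to words}\label{sec_words}

\subsection{Inner and outer dynamics}

The Glauber dynamics can disconnect a column of width one. To avoid this, we compare it with two modified dynamics, built from the same clocks and coins. Modifications at the poles are also used in~\cite{CSS,LST1}.

The \emph{inner} dynamics differs from the Glauber dynamics in two ways. First, a $+$ spin that has exactly two $-$ neighbours, on opposite sides, is not updated. Second, after each update, unstable $-$ spins are flipped until none is left. The \emph{outer} dynamics is defined by exchanging the roles of $+$ and $-$.

\begin{lemm}\label{lemm_order}
An inclusion $\D\subset\D'$ between finite droplets is preserved if $\D$ follows the inner dynamics and $\D'$ any of the three dynamics. The same holds if $\D'$ follows the outer dynamics and $\D$ any of the three.
\end{lemm}
\begin{proof}
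For a given block and coin, each of the three update maps is monotone. (Flipping unstable $-$ spins yields the largest sub-droplet without such spins, which is a monotone operation.) Applied to the same droplet, the inner, Glauber and outer updates give increasing results.
\end{proof}

\begin{rmk}
If the inner and outer dynamics start without unstable spins, a droplet lying between them still does so after any of its unstable spins is flipped. Theorems~\ref{theo_rate} and~\ref{theo_clt} therefore also hold when unstable spins flip at a higher rate, or instantaneously as in~\cite{Dag}.
\end{rmk}

\subsection{The dynamics on words}

A \emph{contour} is a closed path $(x(j))_j$ in $\Z^2$, extended periodically to $j\in\Z$ and linearly to $j\in\R$. Its \emph{letters} are the unit vectors $e_j=x(j+1)-x(j)$. A \emph{swap} at $i$ exchanges $e_{i-1}$ and $e_i$, so that $x(i)$ becomes $x(i-1)+x(i+1)-x(i)$. A \emph{reduction} deletes two opposite letters that are adjacent or separated by one letter. Neither operation increases the number of sign changes in the cyclic sequence of horizontal letters, or of vertical letters.

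A contour without adjacent opposite letters is \emph{tame} if, for any two vertices at distance at most $10$, the shorter arc between them omits one of the four letters. Such an arc is self-avoiding, so a tame contour is simple.

\begin{lemm}\label{lemm_words}
As long as the boundary of the inner (or outer) droplet is a tame contour, it evolves as follows. A swap occurs at each vertex at rate $N^2/2$. It is immediately followed by at most one reduction, and by exactly one if it makes two opposite letters adjacent.
\end{lemm}
\begin{proof}
Consider the inner dynamics and a block with at least two sides on the contour. If two opposite sides are on the contour, then by tameness they are the ends of a pattern $(e,\dots,e,e',-e,\dots,-e)$. The block lies in a column of width one, which ends with an unstable block $(e,e',-e)$. There is no such $-$ column. In a $+$ column, only the last block can flip. It does so at rate $N^2$, and $(e,e',-e)$ becomes $(e')$. This is the same as a swap at either of its two corners, followed by a reduction.

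All other blocks that can flip have exactly two, consecutive, sides on the contour. They flip at rate $N^2/2$, which is a swap. An unstable $-$ spin is created only if the swap occurs at a corner of a pattern $(e,e',e',-e)$. The pattern then becomes $(e',e')$, which is a reduction. By tameness there is no letter $-e'$ nearby, so no other $-$ spin becomes unstable. Finally, swaps of equal letters have no effect.
\end{proof}

\subsection{The smoothed contour and good contours}

We first choose coordinates around $\gamma_t$. Mollify the signed distance to $\gamma_t$ in space and time, at a small scale depending on $\rho$. Its zero set is a smooth family of curves, $C^1$-close to the $\gamma_t$. Parametrise it at constant speed by $z\in\R/\len\Z$ at time $0$, and transport $z$ by the normal motion. Take normal coordinates around these curves, and replace the normal coordinate by the integral of the Jacobian along the normal. This gives \emph{area-preserving} tubular coordinates $\Psi_t(z,r)$, $|r|<r_0$, with $r$ increasing outwards. The derivatives of $\Psi$ and of its inverse are $O(1)$.

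In these coordinates, $\gamma_t$ is the graph of a function $\bar u_t$ with $|\bar u|\le r_0/2$, and $\partial_t\bar u$, $\partial_z\bar u$, $\partial_z^2\bar u$ are $O(1)$. By interpolation, $\partial_z\bar u$ and $\tg$ are Lipschitz in $z$ and $\frac12$-H\"older in $t$.

Fix a smooth even probability density $\chi$ supported in $[-1,1]$. The \emph{smoothed contour} is:
\begin{equation}
X(j):=\int x(j+ny)\chi(y)\,dy,\qquad j\in\R .
\end{equation}
At time $t$, let $z(j)$ be the $z$ coordinate of $X(j)/N$, and let $\tg(j)$ be the tangent to $\gamma_t$ at the point with coordinate $z(j)$.

\begin{defi}
Consider a contour without adjacent opposite letters, whose horizontal and vertical letters each change sign at most $k$ times. It is good at time $t$ if:
\begin{itemize}
\item[(G1)] on each interval of length $10n$, $x$ is within distance $H$ of an affine map;
\item[(G2)] $X/N$ runs once, with $z'>0$, along the graph of a function $\bar u_t+w_t$, where $\|w_t\|_\infty\le N^{-2/5}$ and $\|\partial_zw_t\|_\infty\le\omega$;
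\item[(G3)] $\tg(j)\cdot e_j\ge-1/2$ for each $j\in\Z$.
\end{itemize}
\end{defi}

Write $\#_e(J)$ for the number of letters $e$ in an interval $J$.

\begin{lemm}\label{lemm_good}
A good contour is tame, and the following holds.
\begin{enumerate}
\item $|x-X|\le2H$ and $|X^{(q)}|\lesssim H/n^q$ for $2\le q\le4$.
\item $1-C\Theta\le\|X'\|_1\le1$, and $\|X'\|_1=1$ outside a set of measure $O(n)$ in each period.
\item $X'(j)/|X'(j)|=\tg(j)+O(\omega)$ and $\|\partial_z^2w_t\|_\infty\lesssim\Theta/\ell$.
\item If $\tg(i)\cdot e\le3\omega$, then $\#_e([i-5M,i+5M])\lesssim H/K+\|x-X\|_\infty\lesssim H$.
\end{enumerate}
\end{lemm}
\begin{proof}
Item 1 follows from (G1), as smoothing preserves affine maps. Let $v$ be the slope of the affine map on an interval of length $10n$. This length is the total variation of the two coordinates of $x$, hence a sum of at most $2k+2$ of their increments. Thus $10n\le10n\|v\|_1+CH$. Since $X'=v+O(\Theta)$ in the middle of the interval, the lower bound of item 2 follows. Moreover, $X'(j)$ is an average of letters. Its norm is $1$ unless $[j-n,j+n]$ meets both letters of one of the at most $2k$ sign changes. Item 3 follows from (G2) and items 1 and 2.

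For item 4, $\#_e$ is a sum of at most $k+1$ increments of $x\cdot e$. Replace $x$ by $X$ and use $X'\cdot e\lesssim\omega+M/N\lesssim\omega$, together with $M\omega=H/K$.

Finally, $z'$ is of order $1/N$. Two vertices at distance at most $10$ therefore have indices at distance $O(H)$. Between them, one component of $\tg$ has constant sign and absolute value larger than $1/2$. By (G3), a letter is omitted.
\end{proof}

\subsection{Initial condition and stopping time}

Assume that $\D_0^N$ is $\delta$-close to $D_0$, with $\delta\le N^{-1/2}$. Take the curve parallel to $\gamma_0$ at distance $\delta+C/N$, inside for the inner dynamics and outside for the outer one. It has the same tangents as $\gamma_0$. Dilate it by $N$, translate it slightly into general position, and record the successive nearest points of $\Z^2$ along it. In this contour, each letter $e$ corresponds to a point where $\tg\cdot e\ge0$, and there are at most $k$ sign changes of each type.

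Now perform reductions as long as possible. Only $O(1)$ are needed. Indeed, near a pole the curve needs a length at least of order $\sqrt N$ to move transversally by one unit, so a given sign change is reduced at most once before the number of sign changes drops.

Call the result $x_0$. It has no unstable spin, and it bounds a droplet contained in $\D^N_0$ (respectively containing it) if $C$ is large. It is within $O(1)$ of the dilated curve parametrised by its length in $1$-norm, whose second derivative is $O(1/N)$. Hence $x_0$ is good, (G1) holds with $O(N^{1/3})$ in place of $H$, and:
\begin{equation}\label{eq_initial}
|x_0-X_0|\lesssim N^{1/3},\quad\|w_0\|_\infty\lesssim\delta+\ell^2,\quad\|\partial_zw_0\|_\infty\lesssim\ell,\quad\tg(j)\cdot e_j\ge-1/8 .
\end{equation}

In Sections~\ref{sec_poles}--\ref{sec_clt}, $x_t$ is the contour of the inner or outer dynamics started from $x_0$, and:
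\begin{equation}
\zeta:=\inf\{t\le T:x_t\text{ is not good}\},\qquad\inf\emptyset=\infty .
\end{equation}
All martingales are stopped at $\zeta$.

A \emph{grid time} is a multiple of $N^{-10}$. The total swap rate is $O(N^6)$, so w.o.p.\ there are at most $K$ transitions between two consecutive grid times. One transition changes $x$ and the counts $\#_e$ by $O(1)$, $w$ by $O(1/N)$ and $\partial_zw$ by $O(1/n)$. The estimates below thus extend from grid times to all times.

\section{Behaviour of the poles}\label{sec_poles}

This section improves (G1) and (G3).

\begin{prop}\label{prop_local}
W.o.p., at each grid time $t<\zeta$, (G1) holds with $CH/K$ in place of $H$, and (G3) holds with $-1/4$ in place of $-1/2$.
\end{prop}

The main point is that a good contour could have a thin spike of height $H$ at a pole, which is hardly visible on $X$. We show that such spikes are diluted by the swaps.

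\subsection{Number of reductions and local heat equation}

\begin{lemm}\label{lemm_red}
For $t'<t<\zeta$, the number of reductions during $[t',t]$ is $O(N(t-t')+N^{3/5})$.
\end{lemm}
\begin{proof}
By (G2) and Lemma~\ref{lemm_good}, the contours $x_{t'}$ and $x_t$ can be parametrised so as to stay at distance $d\lesssim N(t-t')+N^{3/5}$ from each other. The length of $x_{t'}$ is a sum of at most $2k$ absolute increments of its coordinates. The corresponding increments of $x_t$ show that the length has decreased by at most $4kd$. Each reduction decreases it by $2$.
\end{proof}

Fix a grid time $t$ and set $t_0=(t-m^2/N^2)_+$. On $\{t<\zeta\}$ there are $O(N^{3/5})$ reductions during $[t_0,t]$. Choose a vertex of $x_{t_0}$, the \emph{mark}, and index the later contours so that the mark keeps index $0$. If a reduction suppresses the mark, move it to the first vertex of the modified piece. Each vertex of $x_t$ is the mark for some choice at time $t_0$. By a union bound, the statements below hold for all $t$ and all marks at once.

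Let $\varphi_{t'}(j)$ stand either for $x_{t'}(j)-x_{t_0}(0)$, or for the indicator that the $j$-th letter at time $t'$ is a given $e$. In both cases, swaps give $\varphi$ the drift $\frac{N^2}2\Delta\varphi$, with $\Delta$ the discrete Laplacian. For deterministic weights $F$, therefore:
\begin{equation}\label{eq_local}
\Big[\sum_jF_{t'}(j)\varphi_{t'}(j)\Big]_{t_0}^{t}
=\int_{t_0}^t\sum_j\varphi_{t'}(j)\Big(\partial_{t'}+\frac{N^2}2\Delta\Big)F_{t'}(j)\,dt'+\text{martingale}+\text{reductions}.
\end{equation}
The last term is the sum of the jumps caused by reductions. A reduction deletes two letters, and shifts by $O(1)$ the indices of the letters that lie beyond it as seen from the mark.

Let $q_\sigma$ be the kernel of $e^{\sigma\Delta/2}$. For $\sigma\le m^2$, its tails beyond $M/2$ are $O(e^{-cK^2})$. These tails, and with them the periodic repetition of the contour, are negligible in what follows and are not written.

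Take $F_{t'}=q_{N^2(t-t')}(j-\cdot)$ and $\varphi=x-x_{t_0}(0)$. The integral in~\eqref{eq_local} vanishes, and the bracket of the martingale is $O\big(\int_0^{m^2}(1+\sigma)^{-1/2}d\sigma\big)=O(m)$. Let $R$ be the number of reductions during $[t_0,t]$ at an index in $[-M,M]$, and write $q=q_{N^2(t-t_0)}$. By~\eqref{eq_bernstein}, w.o.p.\ on $\{t<\zeta\}$:
\begin{equation}\label{eq_heat}
\forall |j|\le5n,\qquad\Big|x_t(j)-\sum_iq(j-i)x_{t_0}(i)\Big|\lesssim K\sqrt m+R .
\end{equation}
The same holds with $t$ replaced by any grid time in $[t_0,t]$. Since $R\lesssim N^{3/5}$, the mark moves by $O(m)$ in the plane. As a consequence:
\begin{equation}\label{eq_tangent}
\tg(j)\text{ varies by }O(M/N)=o(\omega)\text{ for }|j|\le10M\text{ and times in }[t_0,t].
\end{equation}
Finally, each individual letter jumps left and right at rate $N^2/2$ until it is deleted. By~\eqref{eq_bernstein} and Lemma~\ref{lemm_red}, w.o.p.\ on $\{t<\zeta\}$:
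\begin{equation}\label{eq_letters}
\text{the distance from each letter to the mark varies by at most }3M\text{ during }[t_0,t].
\end{equation}

\subsection{Absence of spikes}

\begin{lemm}\label{lemm_spike}
W.o.p., for each $t<\zeta$, vertex $i$ and letter $e$ with $\tg(i)\cdot e\le\omega$:
\begin{equation}\label{eq_spike}
\#_e([i-4M,i+4M])\lesssim H/K .
\end{equation}
Moreover, $R\lesssim H/K$ in~\eqref{eq_heat}.
\end{lemm}
\begin{proof}
Let $\psi$ be smooth, with $\one_{[-3,3]}\le\psi\le\one_{[-7/2,7/2]}$. We use~\eqref{eq_local} with $\varphi(j)=\one_{e_j=e}$.\\

\noindent\textbf{Step 1: short windows.} We claim that $\#_e([-3n,3n])\lesssim H/K$ at time $t$ if $\tg(0)\cdot e\le2\omega$ at that time. Take $F_{t'}=q_{N^2(t-t')}*\psi(\cdot/n)$, so that the integral in~\eqref{eq_local} vanishes. By~\eqref{eq_tangent} and item 4 of Lemma~\ref{lemm_good}, $\#_e([-5M,5M])\lesssim H$ throughout $[t_0,t]$.

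If $t_0>0$, then $F_{t_0}\lesssim n/m$ and the initial term is $O(H/K)$. If $t_0=0$, the same bound follows from item 4 and~\eqref{eq_initial}. Since $\sum_j|\nabla F(j)|^2\lesssim1/n$, the martingale has bracket $O(m^2/n)$. It is thus $O(K^2N^{1/3})$ w.o.p. In a reduction, deleting letters can only decrease the sum, while shifting the others changes it by $O(H/n)$. Reductions therefore add at most $CN^{3/5}H/n\le H/K$. This proves the claim.\\

\noindent\textbf{Step 2: long windows.} The letters $e$ in $[i-4M,i+4M]$ lie in at most $k+1$ intervals free of the letter $-e$. By Step 1, at most $CH/K$ of them are within $3n$ of an end of such an interval. At distance more than $n$ from the ends, $X'\cdot e$ is the smoothed indicator of the letter $e$. The number of remaining letters is thus at most $\int_{i-4M}^{i+4M}(X'\cdot e)_+\lesssim M\omega=H/K$. This proves~\eqref{eq_spike}.\\

\noindent\textbf{Step 3: reductions.} Choose a horizontal and a vertical letter $e$ with $\tg(0)\cdot e\le0$ at time $t_0$. Each reduction deletes one of these two letters. For each of them, use~\eqref{eq_local} with the fixed weight $F=\psi(\cdot/M)$. By~\eqref{eq_tangent}, the bound~\eqref{eq_spike} applies with $i=0$ throughout $[t_0,t]$. The boundary terms are then $O(H/K)$ and the integral is $O(m^2M^{-2}H/K)$. The martingale has bracket $O(m^2/M)$, so it is $O(KN^{1/3})$. The shifts contribute $O(N^{3/5}M^{-1}H/K)$. The only terms left are the deletions. They are non-positive, and equal to $-1$ for reductions in $[-M,M]$. Hence $R\lesssim H/K$.
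\end{proof}

\subsection{Proof of Proposition~\ref{prop_local}}

\noindent\textbf{Improvement of (G1).} By~\eqref{eq_heat} and Lemma~\ref{lemm_spike}, for $|j|\le5n$:
\begin{align}
x_t(j)-x_t(0)&=\sum_iq(i)\big[X_{t_0}(i+j)-X_{t_0}(i)\big]\nonumber\\
&\quad+\sum_i\big[q(j-i)-q(-i)\big](x_{t_0}-X_{t_0})(i)+O(H/K).
\end{align}
The second sum is $O(Hn/m)=O(H/K)$ if $t_0>0$, and $O(N^{1/3})$ if $t_0=0$. For the first sum, let $v=\tg(0)/\|\tg(0)\|_1$ at time $t_0$. On $[-M,M]$ one has $X'_{t_0}=\|X'_{t_0}\|_1v+O(\omega)$. Moreover, $1-\|X'_{t_0}\|_1$ is at most twice the smoothed indicator of the two letters chosen in Step 3 above. By~\eqref{eq_spike}, its integral over $[-M,M]$ is $O(H/K)$. The first sum is therefore $jv+O(n\omega+H/K)=jv+O(H/K)$, as required.\\

\noindent\textbf{Improvement of (G3).} Suppose that the letter $e$ following the mark at time $t<\zeta$ satisfies $\tg(0)\cdot e<-1/4$. Letters are never created. By~\eqref{eq_tangent}--\eqref{eq_letters}, throughout $[t_0,t]$ this letter was at an index $j$ with $\tg(j)\cdot e<-1/5$. If $t_0=0$, this contradicts~\eqref{eq_initial}. Otherwise $X'(j)\cdot e\le-1/10$, so by (G1) there was at all times a letter $-e$ within $C_1H$ of it, for some constant $C_1$.

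Cut $[t_0,t]$ into $m^2/H^2$ slots of length $H^2/N^2$. Suppose that two opposite letters are within $C_1H$ of each other at the beginning of a slot. Until the next reduction they perform independent random walks, and a reduction occurs at the latest when they become adjacent. Conditionally on the past, a reduction or $\zeta$ thus occurs in the slot with probability at least some $c>0$. By~\eqref{eq_bernstein}, w.o.p.\ the situation above forces at least $cm^2/(2H^2)=cK^8N^{3/5}/2$ reductions during $[t_0,t]$. This contradicts Lemma~\ref{lemm_red}.\qed

\section{Action of the generator and linearisation}\label{sec_generator}

\subsection{The linearised equation}

Let $g(t,z)$ be smooth and set $G(t,\Psi_t(z,r))=g(t,z)$, with a cutoff for $|r|>3r_0/4$. Let $D^w$ be the domain bounded by the graph of $\bar u_t+w$. Since $\Psi_t$ preserves area:
\begin{equation}\label{eq_area}
\int_{D^w}G-\int_{D_t}G=\int gw\,dz .
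\end{equation}
The tangent angle of the graph of a function $u$ is a smooth function $\vartheta(t,z,u,\partial_zu)$, strictly decreasing in its last argument. Let $\alpha$ be a primitive of $a$, so that $a\kappa\,ds=d\alpha(\vartheta)$. Let also $\beta(t,z,r)$ be the time derivative of the coordinate $z$ at a fixed point of the plane. An integration by parts in~\eqref{eq_weak} gives:
\[
\mathcal F_{t,G}(D^w)-\mathcal F_{t,G}(D_t)=\int w\,\partial_tg\,dz+\int\Big[\alpha(\vartheta[\bar u+w])-\alpha(\vartheta[\bar u])+\int_{\bar u}^{\bar u+w}\beta\,dr\Big]\partial_zg\,dz .
\]
As $\alpha'$ is Lipschitz, a Taylor expansion yields:
\begin{equation}\label{eq_taylor}
\mathcal F_{t,G}(D^w)-\mathcal F_{t,G}(D_t)=\int\big[w\,\partial_tg-(A\partial_zw+Bw)\partial_zg\big]dz+O\big(\|w\|_{C^1}^2\|\partial_zg\|_{L^1}\big).
\end{equation}
The coefficients $A,B$ are bounded, Lipschitz in $z$ and $\frac12$-H\"older in $t$, with $A\ge c>0$.

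Let $p(t,z;t',y)$ be the fundamental solution of $\partial_tw=\partial_z(A\partial_zw+Bw)$, and $P_{t',t}$ the associated operator. The coefficients are taken constant in time after $T$. We need the following standard bounds, recalled in Appendix~\ref{app_linear}. For $i,j\in\{0,1\}$ and $0<\sigma=t-t'\le T+1$:
\begin{align}
|\partial_z^i\partial_y^jp(t,z;t',y)|&\lesssim\sigma^{-(1+i+j)/2}e^{-c|z-y|^2/\sigma},\label{eq_gauss}\\
\|\partial_z^i(P_{t',t}f-f)\|_\infty&\lesssim\sigma^{1-i/2}\|f\|_{W^{2,\infty}},\qquad\|P_{t',t}f\|_{C^i}\lesssim\|f\|_{C^i}.\label{eq_semigroup}
\end{align}

\subsection{Evolution of the smoothed contour}

Let $J_i(g)$ be the change in $\int gw\,dz$ caused by a swap at $i$, before any reduction. Let $\M_t(g)$ be the sum of these jumps up to time $t\wedge\zeta$, minus its compensator.

\begin{prop}\label{prop_generator}
The martingale $\M(g)$ has jumps $O(N^{-2}\|g\|_\infty)$ and bracket $O\big(N^{-1}\iint g^2\,dz\,dt\big)$. For $t<\zeta$:
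\begin{equation}\label{eq_evolution}
\Big[\int gw\,dz\Big]_0^t=\int_0^t\!\!\int\big[w\,\partial_tg-(A\partial_zw+Bw)\partial_zg\big]dz\,dt'+\M_t(g)+\mathcal R_t(g),
\end{equation}
where, the sum running over the times of the reductions:
\begin{equation}\label{eq_remainder}
|\mathcal R_t(g)|\lesssim\Theta^2\int_0^t\|g_{t'}\|_{W^{1,1}}\,dt'+\frac H{N^2}\sum_{t'\le t}\|g_{t'}\|_\infty .
\end{equation}
\end{prop}
\begin{proof}
\textbf{1) Swaps.} A swap at $i$ adds to $X$ the function $Y_i(j)=(e_i-e_{i-1})\phi(j-i)$, where $\phi\lesssim1/n$ is a probability density supported in $[-n-1,n+1]$. It changes $w$ by $O(1/(Nn))$, on an interval $I_i$ of length $O(\ell)$. Hence $|J_i(g)|\lesssim N^{-2}\ell^{-1}\int_{I_i}|g|$. Each point lies in $O(n)$ intervals $I_i$, and the bounds on the jumps and bracket follow by Jensen's inequality.

To compute the compensator, integrate $G$ over the region swept by $(X+\lambda Y_i)/N$, $0\le\lambda\le1$. Write $\wedge$ for the determinant. Since $Y_i\wedge Y_i'=0$:
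\begin{align}
J_i(g)&=\frac1{N^2}\int_0^1\!\!\int G\Big(\frac{X+\lambda Y_i}N\Big)\,Y_i\wedge X'\,dj\,d\lambda\nonumber\\
&=\frac1{N^2}\int G\Big(\frac XN\Big)\,Y_i\wedge X'\,dj+O\Big(\frac1{N^2n^2}\int_{I_i}|\partial_zg|\Big).\label{eq_jump}
\end{align}
Multiply by $N^2/2$ and sum over $i$. The errors add up to $O(n^{-1}\|\partial_zg\|_{L^1})$. In the main term:
\[
\sum_iY_i(j)=X(j+1)+X(j-1)-2X(j)=X''(j)+O(H/n^4).
\]
With $\theta$ the tangent angle of $X$, one has $\frac12X''\wedge X'=-\|X'\|_1^2a(\theta)\theta'$, as in~\eqref{eq_key}. By Lemma~\ref{lemm_good}, replacing $\|X'\|_1$ by $1$ changes this quantity by $O(\Theta H/n^2)$, on a set of measure $O(n)$. Since $n^{-1}+NH/n^4\le\Theta^2$ and $\|g\|_\infty\lesssim\|g\|_{W^{1,1}}$, we get:
\begin{equation}
\frac{N^2}2\sum_iJ_i(g)=-\int_{\partial D^w}G\,a\kappa\,ds+O\big(\Theta^2\|g\|_{W^{1,1}}\big).
\end{equation}
Thus $\int_{D^w}G$ has drift $\mathcal F_{t,G}(D^w)$ up to this error and to the reductions. Subtracting~\eqref{eq_weak} and using~\eqref{eq_area}--\eqref{eq_taylor} with (G2) gives~\eqref{eq_evolution} and the first term of~\eqref{eq_remainder}.\\

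\noindent\textbf{2) Reductions.} Index the contour so that the reduction replaces $x(j)$ by $x(j+2)$ for $j\ge1$, and leaves $x(j)$ unchanged for $j\le0$. Let $\tilde X$ be the new smoothed contour. Outside $|j|\le n+3$, it coincides with $X$ up to a shift of the parameter. Inside, $|\tilde X-X|\le2$.

Let $\nu$ be a unit vector orthogonal to $X'(0)$. By Lemma~\ref{lemm_good}, $\nu\cdot x$ varies by $O(H)$ on $[-3n,3n]$, and $\nu\cdot X'=O(\Theta)$ there. Summing by parts against $\phi$, whose total variation is $O(1/n)$, we find:
\[
\nu\cdot(\tilde X-X)(j)=\sum_{i\ge1}\phi(j-i)\,\nu\cdot\big(x(i+2)-x(i)\big)=O(H/n).
\]
The displacement is thus tangential up to $O(\Theta)$, and $\tilde X$ lies within $O(\Theta)$ of the curve $X$. So $w$ changes by $O(\Theta/N)$ on an interval of length $O(\ell)$, and $\int gw\,dz$ changes by $O(HN^{-2}\|g\|_\infty)$.
\end{proof}

\subsection{The contour remains good}

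Set $\tau=K^{-8}\ell^2$ and, for $t'\le t$:
\begin{equation}
g^{t,z}(t',y):=p(t+\tau,z;t',y),\qquad Z^N(t,z):=\sqrt N\,\M_t(g^{t,z}).
\end{equation}
A \emph{grid point} is a pair $(t,z)$ with $t$ a grid time and $z$ in a regular subdivision of $\R/\len\Z$ of mesh of order $N^{-10}$.

\begin{prop}\label{prop_main}
W.o.p., $\zeta=\infty$ and, at each grid point:
\begin{equation}\label{eq_main}
\big|w_t(z)-N^{-1/2}Z^N(t,z)\big|\lesssim\delta+N^{-3/5}.
\end{equation}
\end{prop}
\begin{proof}
Let $t<\zeta$. The functions $g^{t,z}$ and $\partial_zg^{t,z}$ solve the adjoint equation in $(t',y)$. They are $C^1$ in $y$ with time derivative in $L^2$, so~\eqref{eq_evolution} applies to them by approximation, and the double integral vanishes. For $i\in\{0,1\}$, we obtain:
\begin{equation}\label{eq_duhamel}
\partial_z^iP_{t,t+\tau}w_t(z)=\partial_z^iP_{0,t+\tau}w_0(z)+\M_t(\partial_z^ig^{t,z})+\mathcal R_t(\partial_z^ig^{t,z}).
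\end{equation}
By~\eqref{eq_gauss}, the $W^{1,1}$ and uniform norms of $\partial_z^ig^{t,z}(t',\cdot)$ are $O((t+\tau-t')^{-(1+i)/2})$. We estimate the sum in~\eqref{eq_remainder} by splitting $t+\tau-t'$ dyadically and using Lemma~\ref{lemm_red}:
\begin{align*}
|\mathcal R_t(g^{t,z})|&\lesssim\Theta^2+HN^{-2}\big(N+N^{3/5}\tau^{-1/2}\big)\lesssim N^{-3/5},\\
|\mathcal R_t(\partial_zg^{t,z})|&\lesssim\Theta^2\log N+HN^{-2}\big(N\log N+N^{3/5}\tau^{-1}\big)\lesssim\ell .
\end{align*}
By~\eqref{eq_semigroup} and item 3 of Lemma~\ref{lemm_good}, the left-hand side of~\eqref{eq_duhamel} differs from $\partial_z^iw_t(z)$ by $O(\tau^{1-i/2}\Theta/\ell)$. This is $O(\ell^2)$ for $i=0$ and $O(K^3\ell)$ for $i=1$. The term containing $w_0$ is $O(\delta+\ell^2)$ for $i=0$ and $O(\ell)$ for $i=1$, by~\eqref{eq_initial}. This proves~\eqref{eq_main} for $t<\zeta$.

The two martingales have brackets $O(N^{-1})$ and $O(N^{-1}\tau^{-1/2})=O(K^4\ell^2)$, and jumps $O(N^{-1})$. By~\eqref{eq_bernstein}, w.o.p., at each grid time $t<\zeta$:
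\[
\|w_t\|_\infty\lesssim KN^{-1/2},\qquad\|\partial_zw_t\|_\infty\lesssim K^3\ell=\omega/K .
\]
Together with Proposition~\ref{prop_local}, this shows that (G1)--(G3) hold at these times with a margin that $O(K)$ transitions cannot use up. If $\zeta$ were finite, the last grid time before $\zeta$ would give a contradiction.
\end{proof}

\begin{lemm}\label{lemm_tight}
Extend $Z^N$ from grid points by bilinear interpolation. For each $p\ge1$, $\E\|Z^N\|_\infty^p\le C_p\len$. For a fixed regular solution, $(Z^N)_N$ is tight for the uniform norm.
\end{lemm}
\begin{proof}
Take two distinct grid points at distance $d\le1$, and extend each $g^{t,z}$ by $0$ after time $t$. The difference of the two values of $Z^N$ is the final value of a martingale. By Proposition~\ref{prop_generator} and~\eqref{eq_holder} below, its bracket is $O(d^{1/4})$. Its jumps are $O(N^{-3/2}\tau^{-1/2})=O(N^{-1})=O(d^{1/10})$. The Burkholder--Rosenthal inequality bounds its $L^p$ norm by $C_pd^{1/10}$. As $Z^N(0,\cdot)=0$, Kolmogorov's criterion on each of $O(\len)$ unit intervals gives both claims.
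\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo_rate}]
If $\zeta=\infty$, then $x_t/N$ is within $2H/N\le N^{-3/5}$ of $X_t/N$, so the droplet it bounds is $O(N^{-3/5})$-close to $D^{w_t}$. Proposition~\ref{prop_main}, Lemma~\ref{lemm_tight} and Markov's inequality prove the claim for the inner and outer dynamics started from $x_0$. Lemma~\ref{lemm_order} concludes the proof. It also shows that the theorem holds for each of the three dynamics.
\end{proof}

\section{Convergence of the fluctuation field}\label{sec_clt}

In this section, the regular solution does not depend on $N$ and $\delta=o(N^{-1/2})$.

\subsection{Density of corners}

Local equilibrium is only needed to identify the bracket of $\M$, and no rate is required.

\begin{lemm}\label{lemm_corner}
For continuous $\varphi(t,z)$, let $Q_t=\one_{t<\zeta}\,N^{-1}\sum_i\varphi(t,z(i))\one_{e_{i-1}\ne e_i}$, where the sum runs over the vertices of $x_t$. Then, in probability:
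\begin{equation}
\lim_{N\to\infty}\int_0^TQ_t\,dt=2\int_0^T\!\!\int_{\gamma_t}\varphi\,\mu(\theta)\,ds\,dt .
\end{equation}
\end{lemm}
\begin{proof}
Fix $t>0$, set $t_0=t-m^2/N^2$ and condition on the past up to time $t_0<\zeta$. For all marks but $O(M)$, the letters in $[-10M,10M]$ at time $t_0$ belong to a set of two perpendicular letters. Every reduction involves a letter outside this set. By~\eqref{eq_letters}, w.o.p.\ there is thus no reduction in $[-5M,5M]$ before time $t$.

We can therefore couple the two letters adjacent to the mark at time $t$ with two neighbouring sites of a SSEP on $\Z$ at time $m^2$. Its initial condition $\xi$ is the indicator of the vertical letters at time $t_0$. The coupling fails only if the backward path of one of the two sites leaves $[-5M,5M]$, which has negligible probability.

The mean of this SSEP at time $\sigma$ is $f_\sigma=q_\sigma*\xi$. By Lemma~\ref{lemm_good}, at both sites $f_{m^2}=f+O(\omega+H/m)$, where $f=|\sin\theta|/\|\tg\|_1$ and $\tg=\tg(0)$. The covariance of two distinct sites evolves by the generator of two exclusion particles, with a source $-\frac12|\nabla f_\sigma|^2$ when they are adjacent (see e.g.~\cite{FPSV}). One has $|\nabla f_\sigma|^2\lesssim(1+\sigma)^{-1}$. The distance between the two particles is a reflected random walk, so they are adjacent at time $\sigma$ with probability $O((1+\sigma)^{-1/2})$. The covariance is therefore of order at most:
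\[
\int_0^{m^2}(1+m^2-\sigma)^{-1/2}(1+\sigma)^{-1}d\sigma=o(1).
\]
The mark is thus a corner at time $t$ with probability $2f(1-f)+o(1)$.

There are $N\|\tg\|_1(1+o(1))$ marks per unit length of $\gamma_t$, and $\|\tg\|_1f(1-f)=\mu(\theta)$. The marks move by $o(N)$, and only $O(N^{3/5})$ of them merge. It follows that the conditional expectation $\bar Q_t$ of $Q_t$ converges in probability to $2\int_{\gamma_t}\varphi\mu\,ds$. Finally, the variables $Q_t-\bar Q_t$ are bounded, and uncorrelated at times more than $m^2/N^2$ apart. Their time integral vanishes in $L^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo_clt}}

Let $g$ be smooth. One has $J_i(g)=0$ unless $i$ is a corner. If $i$ is a corner and there are no opposite letters within $3n$ of it, then $X'$ is a convex combination of $e_{i-1}$ and $e_i$ on the support of $Y_i$. There, $(e_i-e_{i-1})\wedge X'=e_i\wedge e_{i-1}=\pm1$, and~\eqref{eq_jump} gives $N^2J_i(g)=\pm g(t,z(i))+o(1)$. Only $O(n)$ vertices are excluded. By Lemma~\ref{lemm_corner}:
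\begin{equation}
N\langle\M(g)\rangle_T=\frac{N^3}2\int_0^{T\wedge\zeta}\sum_iJ_i(g)^2dt\longrightarrow\int_0^T\!\!\int_{\gamma_t}g^2\mu\,ds\,dt\quad\text{in probability}.
\end{equation}
The jumps of $\sqrt N\M(g)$ vanish uniformly. By the martingale central limit theorem~\cite[Chapter VIII]{JS}, $\sqrt N\M_T(g)$ converges in law to $\int_\Sigma g\sqrt\mu\,dW$.

By the bound on the bracket in Proposition~\ref{prop_generator}, this extends to test functions that converge in $L^2$. It thus applies to linear combinations of the $g^{t,z}$, which converge in $L^2$ to $p(t,z;\cdot)\one_{[0,t)}$ as $\tau\to0$. With Lemma~\ref{lemm_tight}, we find that $Z^N$ converges in law, for the uniform norm, to:
\begin{equation}\label{eq_mild}
Z(t,z)=\int_0^t\!\!\int_{\gamma_{t'}}p(t,z;t',y)\sqrt\mu\,dW .
\end{equation}

Let $\varsigma=ds/dz$ along $\gamma_t$, a continuous function. By Appendix~\ref{app_linear}, $h=Z/\varsigma$ solves~\eqref{eq_spde}. Set $h^N=Z^N/\varsigma$. As $\Psi_t$ preserves area, the point $\Psi_t(z,\bar u+w)$ is at signed distance $w/\varsigma+O(w^2)$ from $\gamma_t$, and its projection on $\gamma_t$ is within $O(|w|)$ of $\Psi_t(z,\bar u)$. Proposition~\ref{prop_main} and the tightness of $h^N$ therefore prove the theorem for the inner and outer dynamics, with functions $h^N_{\rm in}$ and $h^N_{\rm out}$.

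Run both dynamics with the same clocks and coins. The pair $(h^N_{\rm in},h^N_{\rm out})$ is tight. By Lemma~\ref{lemm_order}, the two components of any limit point are ordered. They have the same law, so they are equal. Hence $\|h^N_{\rm in}-h^N_{\rm out}\|_\infty\to0$ in probability. The Glauber droplet lies between the inner and outer ones, and the theorem holds with $h^N=h^N_{\rm in}$.\qed

\section{The extinction time}\label{sec_extinction}

Let $D$ be a convex body, and take the origin at the point to which $D_t$ shrinks. Constants may now depend on $D$. Up to a martingale, the area of a droplet with tame boundary decreases at rate $2$, an observation that goes back to~\cite{CSS}. We have to show that the droplet does not break up before its area is of order $N^{-1/2}$, and to deal with the possible corners of $D$.

\subsection{Control at all scales}

Set $t_j=2^{j-1}T_*$ for $j\le0$, $t_j=(1-2^{-j-1})T_*$ for $j\ge0$, and $\varrho_j=\varrho(t_j)$.

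\begin{lemm}\label{lemm_chain}
Let any of the three dynamics start $o(N^{-1/2})$-close to $D$, and let $\epsilon>0$. Each of the following events has probability at least $1-\epsilon$ for large $N$.
\begin{enumerate}
\item For a constant $R_\epsilon$, the droplet $\D^N_t$ is $\epsilon\sqrt{T_*-t}$-close to $D_t$ for all $t\le T_*-R_\epsilon N^{-1/2}$.
\item For a time $t_j\le\epsilon$ independent of $N$, one has $y^-+\lambda^-D_{t_j}\subset\D^N_{b^-}$ and $\D^N_{b^+}\subset y^++\lambda^+D_{t_j}$. Here $y^\pm,\lambda^\pm,b^\pm$ are deterministic, $\lambda^\pm\to1$ and $|b^\pm+(\lambda^\pm)^2(T_*-t_j)-T_*|\le\epsilon N^{-1/2}$.
\end{enumerate}
\end{lemm}
\begin{proof}
We prove the inclusions from inside, the others being obtained in the same way. By Proposition~\ref{prop_convex}, the flow on $[t_j,t_{j+1}]$, rescaled diffusively by $\varrho_j$, is a regular solution with parameters independent of $j$. Its duration is at most $1$ and its length is $O(1/\varrho_j)$. We only use the indices with $\varrho_j\ge N^{-2/3}$ if $j\le0$, and $\varrho_j\ge N^{-1/3}$ if $j\geq0$. Theorem~\ref{theo_rate} then applies, with scaling parameter of order $N\varrho_j$.

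Fix $\Lambda\ge1$ and set $d_j=\Lambda\varrho_j^{1/4}N^{-1/2}$. Suppose that at some time $b_j$ the droplet contains $y_j+\lambda_jD_{t_j}$, with $\lambda_j\in[1/2,2]$. Use Lemma~\ref{lemm_order}, and Theorem~\ref{theo_rate} with $p=8$ and $\lambda$ of order $\Lambda\varrho_j^{-1/4}$. Outside an event of probability at most
\begin{equation}\label{eq_fail}
C\Lambda^{-8}\varrho_j+C(N\varrho_j)^{-1},
\end{equation}
the following holds for all $t\in[t_j,t_{j+1}]$. At time $b_j+\lambda_j^2(t-t_j)$, the droplet contains the points of $y_j+\lambda_jD_t$ that are at distance more than $d_j$ from the boundary.

At time $b_{j+1}:=b_j+\lambda_j^2(t_{j+1}-t_j)$, perform a homothety about the centre of the inscribed disk. By the bounds on the inradius and diameter, the droplet contains $y_{j+1}+\lambda_{j+1}D_{t_{j+1}}$, where:
\[
\lambda_j-\lambda_{j+1}=Cd_j/\sqrt{T_*-t_j},\qquad|y_{j+1}-y_j|\lesssim d_j .
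\]
The predicted extinction time $S_j=b_j+\lambda_j^2(T_*-t_j)$ thus changes by $O(d_j)$ at each step.

For the first index, $D_{t_j}$ is $O(N^{-2/3})$-close to $D$. We can therefore start with $b_j=0$ and $|y_j|+|\lambda_j-1|+|S_j-T_*|=o(N^{-1/2})$. Summing geometric series gives, for all the indices used:
\[
|y_j|+|S_j-T_*|\lesssim\Lambda N^{-1/2},\qquad|\lambda_j-1|\lesssim\Lambda N^{-1/4}.
\]
The probabilities~\eqref{eq_fail} add up to $O(\Lambda^{-8})+o(1)$.

At the time $b=b_j+\lambda_j^2(t-t_j)$, one has $\lambda_j^2(T_*-t)=S_j-b$. If $b\le T_*-R_\epsilon N^{-1/2}$, it follows that $(T_*-t)/(T_*-b)=1+O(\Lambda/R_\epsilon)+o(1)$. Since $\gamma_t$ moves at speed $O(1/\varrho(t))$, item 1 follows by taking $\Lambda$ and then $R_\epsilon$ large.

For item 2, take $\Lambda=1$ and stop at a fixed, very negative $j$. Then $|S_j-T_*|\lesssim(\varrho_j^{1/4}+o(1))N^{-1/2}$, and the probability of failure is $O(\varrho_j)+o(1)$.
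\end{proof}

\subsection{The last stage}

Say that a droplet is \emph{line-convex} if its boundary is a simple contour, and each of its rows and columns is an interval. Fix bounds on the diameter and curvature of convex bodies $B$, and let $\epsilon$ be small in terms of these bounds. At each boundary point of $B$, one component of the normal is at least $1/\sqrt2$ in absolute value. Consequently:
\begin{equation}\label{eq_cross}
\begin{gathered}
\text{through each point within }3\epsilon\text{ of }B,\text{ there is a horizontal or vertical line}\\
\text{containing a point of }B\text{ at distance at least }10\epsilon\text{ from }\partial B .
\end{gathered}
\end{equation}

\begin{lemm}\label{lemm_last}
Let $\D^N_0$ be line-convex and $\epsilon$-close to such a body $B^N$. Then its boundary is tame for large $N$. Under the Glauber dynamics, $\mathcal T_N-|\D^N_0|/2\to0$ in probability.
\end{lemm}
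\begin{proof}
Take a vertex of the contour, and suppose for instance that the line in~\eqref{eq_cross} is vertical and meets the deep part of $B^N$ below the vertex. All nearby columns of the droplet are then intervals that contain this deep part. Near the vertex, the contour is therefore the graph of the top ends of these columns. This proves tameness.

The contours have bounded length. After translating and extracting a subsequence, we may assume that $B^N\to B$ and that the contours converge uniformly to a closed Lipschitz curve $\Gamma$. Let $U$ be the open set of points around which $\Gamma$ winds once. Then $|\D_0^N|\to|U|=|U\cup\Gamma|$. For large $N$, the droplet contains any given compact subset of $U$, and lies in any given neighbourhood of $U\cup\Gamma$.

By~\eqref{eq_cross} and line-convexity, a small disk around a point of $U$ is joined to the deep part of $B$ by a strip contained in $U$. Thus $U$ is connected. It is simply connected because $\Gamma$ is connected. Using the half-strip that points away from $B$, one sees in the same way that the complement of $U\cup\Gamma$ is connected.

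By the Riemann mapping theorem, there are then Jordan domains with analytic boundaries, one relatively compact in $U$ and one containing $U\cup\Gamma$, whose areas are arbitrarily close to $|U|$. The result of~\cite{LST2} recalled in Section~\ref{sec_results} applies to both, and monotonicity concludes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{theo_ext}}

Assume first that $(D_t)$ is regular from time $0$, so that its curvature is $O((T_*-t)^{-1/2})$. Run the inner and outer dynamics from the contours $x_0$ of Section~\ref{sec_words}, with $k=2$. Fix a small $\epsilon$ and set $t_N=T_*-R_\epsilon N^{-1/2}$.

A simple contour with two sign changes of each type bounds a line-convex droplet. Work on the event in item 1 of Lemma~\ref{lemm_chain}, for both dynamics. Apply Lemma~\ref{lemm_words} at each transition, and the first claim of Lemma~\ref{lemm_last} after rescaling by $\sqrt{T_*-t}$. This shows that both contours remain tame, and both droplets line-convex, up to time $t_N$.

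A simple contour has four more convex corners than concave ones, so swaps give the rescaled area the drift $-2$. There are $O(N)$ reductions, each changing it by at most $N^{-2}$. For each of the two dynamics, on the above event:
\begin{equation}\label{eq_area_mart}
|\D^N_t|=2(T_*-t)+\mathcal N_t+o(N^{-1/2}),\qquad t\le t_N .
\end{equation}
Here $\mathcal N$ is a martingale, stopped when tameness fails, whose bracket grows at rate $O(1/N)$. For fixed $T<T_*$, Theorem~\ref{theo_clt} and~\eqref{eq_spde_weak} with $G=1$ show that $\sqrt N\mathcal N_T$ converges to a centred Gaussian variable of variance $\int_0^T\int_{\gamma_t}\mu\,ds\,dt$. Since $N\E[(\mathcal N_{t_N}-\mathcal N_T)^2]\lesssim T_*-T$, the variable $\sqrt N\mathcal N_{t_N}$ converges to a centred Gaussian variable of variance $4\sigma_D^2$.

At time $t_N$, the Glauber droplet lies between the inner and outer ones. Continue all three with the Glauber dynamics, and apply Lemma~\ref{lemm_last} after rescaling space by $\sqrt{T_*-t_N}$. By~\eqref{eq_area_mart}, each of the two extremal droplets disappears at time:
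\[
t_N+\tfrac12|\D^N_{t_N}|+o(N^{-1/2})=T_*+\tfrac12\mathcal N_{t_N}+o(N^{-1/2}),
\]
with errors in probability, and outside an event of probability at most $2\epsilon$. These two times bound $\mathcal T_N$ from below and above, and $\epsilon$ is arbitrary. This proves the theorem in the regular case.

For a general convex body, use item 2 of Lemma~\ref{lemm_chain}. The flow starting from $D_{t_j}$ is regular from time $0$, so the previous case applies to it with scaling parameters $\lambda^\pm N$. Outside an event of probability $\epsilon$, the variable $\sqrt N(\mathcal T_N-T_*)$ thus lies, up to $\epsilon$, between two variables that converge to a centred Gaussian law of variance $\frac14\int_{t_j}^{T_*}\int_{\gamma_t}\mu\,ds\,dt$. Letting $\epsilon\to0$ concludes the proof.\qed

\appendix

\section{The linearised flow}\label{app_linear}

\noindent\textbf{Kernel estimates.} Write $\mathsf L_tf=\partial_z(A\partial_zf+Bf)$, and lift the equation to $\R$ so that constants do not depend on $\len$. The bound~\eqref{eq_gauss} with $i=j=0$ is Aronson's estimate~\cite{Aro}. Equations in divergence form with H\"older coefficients satisfy an interior $C^{1+\alpha}$ estimate~\cite[Chapter IV]{Lie}. In particular, a solution bounded by $1$ on a parabolic cylinder of radius $r\lesssim1$ is $O(1/r)$-Lipschitz, for the distance $|z-z'|+|t-t'|^{1/2}$, on the cylinder of radius $r/2$. Applying this to $p$ in $(t,z)$, then to $p$ and $\partial_zp$ in $(t',y)$, gives~\eqref{eq_gauss}.

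The same estimate controls the increments of $g^{t,z}$. Let $(t_1,z_1),(t_2,z_2)$ be at distance $d\le1$. Times $t'$ with $t_1+\tau-t'\le Cd$ contribute $O(d^{1/2})$ to the integral below, by~\eqref{eq_gauss}. The other times contribute $O\big(d\int_d^\infty\sigma^{-3/2}d\sigma\big)$. Thus:
\begin{equation}\label{eq_holder}
\iint\big|g^{t_1,z_1}\one_{t'\le t_1}-g^{t_2,z_2}\one_{t'\le t_2}\big|^2dy\,dt'\lesssim d^{1/2},
\end{equation}
where the times between $t_1$ and $t_2$ are also bounded directly by~\eqref{eq_gauss}.

Since $A,B$ are Lipschitz in $z$, one has $\|\mathsf L_tf\|_\infty\lesssim\|f\|_{W^{2,\infty}}$. The first bound in~\eqref{eq_semigroup} then follows from $P_{t',t}f-f=\int_{t'}^tP_{t'',t}\mathsf L_{t''}f\,dt''$. For the second with $i=1$, write $f(y)=f(z)+O(|y-z|\|f\|_{C^1})$, and use~\eqref{eq_gauss} together with the first bound for $f=1$. Finally, the adjoint equation can be written in non-divergence form with continuous leading coefficient and bounded drift. The $L^p$ theory of strong solutions therefore applies to it~\cite[Chapter VII]{Lie}.\\

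\noindent\textbf{Intrinsic form.} Displace $\gamma_t$ along a Lipschitz vector field $Y$, and set $h=Y\cdot\nr$. The first variation of the tangent angle is $-\nr\cdot\partial_sY=-\partial_sh+\kappa\,Y\cdot\tg$. Writing $a\kappa\,ds=d\alpha(\theta)$ in~\eqref{eq_weak} and integrating by parts, the terms containing $Y\cdot\tg$ cancel. The first variation of $\mathcal F_{t,G}$ is:
\[
\int_{\gamma_t}\big[h\,\partial_t^\perp G-a\,\partial_sh\,\partial_sG\big]ds .
\]
For $Y=w\,\partial_r\Psi_t$ one has $h\,ds=w\,dz$. Comparing with~\eqref{eq_taylor}, we find that almost everywhere on $\Sigma$:
\[
\partial_t^\perp G+\partial_s(a\partial_sG)=(\partial_t+\mathsf L_t^*)g .
\]
The left-hand side only involves derivatives tangent to $\Sigma$. The identity thus holds for any smooth $G$, with $g$ its restriction to $\Sigma$. Hence~\eqref{eq_spde_weak} is the weak form, for $Z=\varsigma h$, of the equation $\partial_tZ=\mathsf L_tZ+\text{noise}$.

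The field~\eqref{eq_mild} solves it by the stochastic Fubini theorem, and is continuous by the proof of~\eqref{eq_holder}. The difference of two solutions is orthogonal to $(\partial_t+\mathsf L_t^*)g$ whenever $g(T,\cdot)=0$ and $\partial_tg,\partial_z^2g\in L^2$, by density. It vanishes by solvability of the adjoint equation.

\section{Proof of Proposition~\ref{prop_convex}}\label{app_convex}

Approximate $a$ uniformly by smooth, positive, $\pi/2$-periodic functions of integral $2$. Approximate $D$ by smooth bodies of positive curvature and equal area. The corresponding flows are smooth and strictly convex until they shrink to a point at time $T_*$, see~\cite{GL,And}. We prove the stated bounds for these flows, uniformly in the approximation. They give compactness, with $C^1$ convergence of the curves at positive times, and~\eqref{eq_weak} passes to the limit. The arguments are those of Tso~\cite{Tso}, Gage--Hamilton~\cite{GH} and Andrews~\cite{And}.

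Let $S(t,\theta)$ be the support function, and let primes denote derivatives in $\theta$. Then $S''+S=1/\kappa$, and the speed $v=a\kappa=-\partial_tS$ satisfies $\partial_tv=(v^2/a)(v''+v)$.\\

\noindent\textbf{Curvature.} Suppose that $D_t$ contains a disk of radius $2r$, and take its centre as the origin. On $[0,t]$, set $\psi=v/(S-r)$. At a maximum point of $\psi$ in $\theta$, one has $v''+v\le\psi(a/v-r)$, and therefore:
\[
\partial_t\psi\le\psi^2(2-rv/a)\le\psi^2(2-r^2\psi/\max a).
\]
It follows that $\psi(t,\cdot)\lesssim r^{-2}+r^{-1}t^{-1/2}$, so that on $\gamma_t$:
\begin{equation}\label{eq_tso}
\kappa\lesssim\mathrm{diam}(D_t)\big(r^{-2}+r^{-1}t^{-1/2}\big).
\end{equation}
By comparison with a shrinking circle, the inradius stays bounded below on some interval $[0,t_1]$. This gives $\kappa\lesssim t^{-1/2}$ there.\\

\noindent\textbf{Inradius and diameter.} Let $E=\int a\log v\,d\theta$. By the previous step, $E(t_1)\le C$. Minkowski's inequality for mixed areas gives:
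\[
\frac{dE}{dt}=\int v(v''+v)\,d\theta\le\frac{\big(\int v(S''+S)\,d\theta\big)^2}{\int S(S''+S)\,d\theta}=\frac{2}{|D_t|}=-\frac d{dt}\log|D_t| .
\]
Thus $E\le C-\log|D_t|$ for $t\ge t_1$. The width of $D_t$ in any direction is $\int|\sin(\theta-\theta_0)|\,v^{-1}\frac a2\,d\theta$ for some $\theta_0$. By Jensen's inequality, it is at least $ce^{-E/2}\ge c'\sqrt{|D_t|}$. The inradius of a planar convex body is at least a third of its minimal width, and its diameter is at most twice its area divided by this width. Both are therefore of order $\sqrt{T_*-t}$, and~\eqref{eq_tso} gives $\kappa\lesssim1/\varrho(t)$.\qed

\end{document}
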